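\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\coker}{\mathrm{coker}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
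\newcommand{\CS}{\mathcal{S}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\arr}{\rightarrow}
\newcommand{\se}{\subseteq}

\begin{document}
\title[The Aomoto scissors congruence groups]{The Aomoto scissors congruence groups and the Steinberg homology of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson, Goncharov, Schechtman and Varchenko attached to a field $F$ the scissors congruence groups $A_n(F)$ of pairs of simplices in $\PP^n$. They conjectured that these groups form a Hopf algebra whose cohomology is the rational $K$-theory of $F$. For every infinite field we prove that
\[
A_n(F)\simeq H_n(\GL_{n+1}(F),\St(F^{n+1})).
\]
We deduce that the product and coproduct of generic pairs extend uniquely to all of $A_\bullet(F)$. They make $A_\bullet(F)\otimes\q$ a Hopf algebra, and its indecomposables form the Goncharov Lie coalgebra of Kupers, Rudenko and Sierra. With a theorem of these authors, this proves the conjectured formula for $K$-theory over every number field and in every weight.
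\end{abstract}
\maketitle

A pair of simplices $(L;M)$ in $\PP^n$ with no common face defines an Aomoto polylogarithm: the integral over $M$ of the logarithmic $n$-form with poles on $L$. Beilinson, Goncharov, Schechtman and Varchenko \cite{BGSV}, \cite{BVGS} turned the formal properties of these integrals into a scissors congruence group $A_n(F)$, defined for any field $F$. They gave a product and a coproduct for pairs in general position, and they conjectured that
\par (I) these operations extend to a Hopf algebra structure on $A_\bullet(F)_\q=\bigoplus_n A_n(F)\otimes\q$,
\par (II) the cohomology of this Hopf algebra is $H^i(A_\bullet(F)_\q)_n\simeq K_{2n-i}^{(n)}(F)_\q$ for $1\le i\le n$.

Weight two was treated in \cite{BGSV}. Goncharov \cite{Gon} and Zhao \cite{Zhao1}, \cite{Zhao2} studied weight three and the extension of the coproduct to pairs in special position. The difficulty in (I) is that the coproduct formula has no meaning for most such pairs, while a product of two generic pairs is made of special ones. Recently Kupers, Rudenko and Sierra \cite{KRS1} defined a Lie coalgebra $\CG(F)$ from the $E_\infty$-homology of general linear groups, and identified it with the motivic Lie coalgebra when $F$ is a number field \cite{KRS2}. They list its comparison with $A_\bullet(F)$ as a problem for future work \cite[\S1.1.3]{KRS1}.

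Our approach parallels an idea of Mirzaii and Torres P\'erez \cite[\S\S7--8]{MT}: a scissors congruence group is a \emph{relative} homology group. They divide a complex of configurations by a subcomplex. In the resulting spectral sequence the first columns vanish, because triangular and diagonal groups have the same homology, and the scissors congruence group is what remains. In this way they identify the refined scissors congruence group with the third homology of $\SL_2$ relative to the monomial matrices, when $-1$ is a square.

We consider $\GL_{n+1}$ relative to all of its proper parabolic subgroups, that is, homology with coefficients in the Steinberg module. Let $F$ be an infinite field. Our first main result (Theorem~\ref{main1}) is an isomorphism, with integral coefficients,
\begin{equation}\label{int1}
H_n(\GL_{n+1}(F),\St(F^{n+1}))\simeq A_n(F).
\end{equation}
The proof also shows that $A_n(F)$ is generated by generic pairs. We then show that the product and the coproduct are well defined on all of $A_\bullet(F)$, again integrally (Propositions~\ref{product} and~\ref{coproduct}). Our second main result (Theorem~\ref{main2}) is that (I) holds for every infinite field, and that there is an isomorphism of Lie coalgebras
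\begin{equation}\label{int2}
A_{>0}(F)_\q/(\text{products})\simeq \CG(F).
\end{equation}
It follows that (II) holds for all number fields (Corollary~\ref{number}). In particular, for a number field and $n\geq 1$ the sequence
\[
0\arr K_{2n-1}(F)_\q\arr A_n(F)_\q\arr\bigoplus_{0<b<n}A_b(F)_\q\otimes A_{n-b}(F)_\q\arr\cdots\arr A_1(F)_\q^{\otimes n}\arr 0
\]
is exact. For an arbitrary infinite field we do not prove (II), but we show that it is equivalent to Conjecture~A.b of \cite{KRS1}.

The proof of \eqref{int1} uses only general position arguments, in the manner of Lee--Szczarba \cite{LS} and Suslin \cite{Sus}. For \eqref{int2} we also use the vanishing theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}. The theorem of \cite{KRS2} enters only in Corollary~\ref{number}.

The paper is arranged as follows. Section~1 presents certain subgroups of the Steinberg module by generators and relations. Section~2 recalls the groups $A_n(F)$ and introduces our complexes. In Section~3 we prove a vanishing theorem for stabilizers, and in Section~4 we deduce \eqref{int1}. Sections~5 and~6 treat the product and the coproduct. Section~7 contains the proof of \eqref{int2} and the applications to $K$-theory.

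\medskip\noindent
{\bf Notations.} Throughout, $F$ is an infinite field, vector spaces are finite dimensional over $F$, and $A_n=A_n(F)$. For a tuple $m=(m_i)$ and a set $J$ of indices, $m_J$ is the corresponding subtuple and $\lan m_J\ran$ is its span. The complement of $J$ in the index set under consideration is $\bar J$, and $\sgn(J,\bar J)$ is the sign of the shuffle that lists $J$ before $\bar J$. Vectors of $V$ are in \emph{general position} if any $\dim V$ or fewer of them are independent. Subspaces $X,S\se V$ are \emph{transverse} if $X\cap S=0$ or $X+S=V$.

\section{The Steinberg module and the complex of allowed vectors}

Let $\dim V=d\geq1$, and let $T(V)$ be the poset of proper nonzero subspaces of $V$. The Steinberg module $\St(V)=\tilde H_{d-2}(T(V),\z)$ is a subgroup of the free abelian group on complete flags. It is generated by the apartments
\[
[v_1,\dots,v_d]=\sum_{\sigma}\sgn(\sigma)\big(\lan v_{\sigma(1)}\ran\subset\lan v_{\sigma(1)},v_{\sigma(2)}\ran\subset\cdots\big)
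\]
of the bases of $V$. We put $\St(0)=\z$, and we let the symbol of a dependent tuple of nonzero vectors be $0$. Then $\sum_{i=0}^d(-1)^i[v_0,\dots,\hat v_i,\dots,v_d]=0$ for all nonzero $v_0,\dots,v_d\in V$ \cite[\S3]{LS}.

Concatenation of bases gives a product $\St(V')\otimes\St(V'')\arr\St(V'\oplus V'')$. Cutting flags at a subspace $W$ gives, after a change of sign depending only on dimensions, the coproduct
\begin{equation}\label{delta}
\delta:\St(V)\arr\bigoplus_W\St(V/W)\otimes\St(W),\qquad
[v]\mapsto\sum_I\sgn(I,\bar I)\,[v_I]\otimes[v_{\bar I}],
\end{equation}
where the term of $I$ lies in the summand $W=\lan v_{\bar I}\ran$.

For $j\geq-1$ let $\Omega_j(V)=\bigoplus_{\dim X=j+1}\St(X)$, the sum being over subspaces of $V$. This is a complex with $\partial[v_0,\dots,v_j]=\sum(-1)^i[v_0,\dots,\hat v_i,\dots,v_j]$, and this formula also holds for dependent tuples. For any $y\neq0$, the map $[v_0,\dots,v_j]\mapsto[y,v_0,\dots,v_j]$ is a contracting homotopy.

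\begin{lem}\label{diff}
If $p_0,\dots,p_q$ are independent and $q\geq1$, then
\[
\sum_{r=0}^q(-1)^r[p_0-p_r,\dots,\widehat{p_r-p_r},\dots,p_q-p_r]=0.
\]
\end{lem}
\begin{proof}
A permutation $(r_0,\dots,r_q)$ determines the flag whose $k$-th member is spanned by the differences of $p_{r_0},\dots,p_{r_k}$. The left side is the sum of these flags, each taken with the sign of its permutation. Interchanging $r_0$ and $r_1$ changes the sign and preserves the flag.
\end{proof}

For a finite subset $\Sigma\se T(V)$ we consider two subposets:
\[
T^\Sigma_\ad=T(V)\setminus\Sigma,\qquad
T^\Sigma_\gen=\{X\in T(V): X\text{ is transverse to every }S\in\Sigma\}.
\]
Note that $T^\Sigma_\gen\se T^\Sigma_\ad$. Let $T^\Sigma$ be either of them, and put $\St^\Sigma=\tilde H_{d-2}(T^\Sigma,\z)\se\St(V)$. A tuple of nonzero vectors is \emph{allowed} if every proper nonzero subspace spanned by a subtuple lies in $T^\Sigma$. Let $C_j^\Sigma$ be the free abelian group on the allowed $(j+1)$-tuples that span $V$. The differential is the usual alternating sum, with non-spanning faces omitted.

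\begin{lem}\label{pres}
The reduced homology of $T^\Sigma$ is concentrated in degree $d-2$, and the apartment map gives an exact sequence
\[
\cdots\arr C^\Sigma_{d+1}\arr C^\Sigma_d\arr C^\Sigma_{d-1}\arr\St^\Sigma\arr0.
\]
\end{lem}
\begin{proof}
For $X\in T^\Sigma\cup\{V\}$, let $K_X$ be the complex of all allowed tuples of vectors of $X$. We claim that $K_X$ has the homology of a point. It suffices to find, for finitely many such tuples $m$, a vector $y\in X$ for which every $(y,m)$ is allowed.

Let $Z$ be spanned by a possibly empty subtuple of $m$, and let $S\in\Sigma$. If $Z=X$ there is nothing to check, so assume $Z\neq X$. In the case $\ad$, the equality $Z+\lan y\ran=S$ forces $y\in S\subsetneq X$. In the case $\gen$ there is nothing to check if $Z+S=V$. Otherwise $Z\cap S=0$, and it suffices to take $y\notin Z+S$. Here $X\not\se Z+S$, since this inclusion would give $X+S\neq V$, hence $X\cap S=0$ and $X=Z$. Thus $y$ need only avoid finitely many proper subspaces of $X$, which proves the claim.

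Let $K'\se K_V$ be the subcomplex of non-spanning tuples. Consider the double complex $\bigoplus K_{X_0}$, summed over the flags $X_0\subset\dots\subset X_p$ of $T^\Sigma$. By the claim, it computes the homology of $T^\Sigma$. It also computes the homology of $K'$, because the members of $T^\Sigma$ containing a given tuple have a least element. Hence
\[
H_j(C^\Sigma_\bullet)=H_j(K_V/K')\simeq\tilde H_{j-1}(T^\Sigma,\z).
\]
The left side vanishes for $j<d-1$ and the right side for $j>d-1$. In degree $d-1$ the isomorphism is the apartment map up to sign, by comparison with the case $\Sigma=\emptyset$ of \cite[\S3]{LS}.
\end{proof}

\section{The Aomoto scissors congruence groups}

Let $\dim V=n+1$. A \emph{simplex} in $\PP(V)$ is a tuple $L=(L_0,\dots,L_n)$ of hyperplanes of $V$. Its \emph{faces} are the nonzero subspaces $L^I=\bigcap_{i\in I}L_i$ with $I\neq\emptyset$. It is \emph{nondegenerate} if $\bigcap_iL_i=0$. In that case we choose a nonzero vector $l_i\in\bigcap_{k\neq i}L_k$ for each $i$, and call $l=(l_0,\dots,l_n)$ its vertices.

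A pair $(L;M)$ is \emph{admissible} if $L$ and $M$ have no common face. It is \emph{generic} if both simplices are nondegenerate and their $2n+2$ vertices are in general position. Following \cite{BGSV}, we put $A_0=\z$. For $n\geq1$, the group $A_n$ is generated by symbols $[L;M]$ for the admissible pairs, with the following relations.
\begin{itemize}
\item[(1)] $[L;M]=0$ if $L$ or $M$ is degenerate.
\item[(2)] $[L;M]$ is alternating in the $L_i$ and in the $M_i$.
\item[(3)] $\sum_{i=0}^{n+1}(-1)^i[L_0,\dots,\hat L_i,\dots,L_{n+1};M]=0$ whenever all terms are admissible, and similarly for $M$.
\item[(4)] $[gL;gM]=[L;M]$ for $g\in\GL(V)$.
\end{itemize}

For a tuple $m$ of nonzero vectors, let $\Sigma(m)$ be the set of proper nonzero subspaces spanned by its subtuples. We write $T^m$ and $\St^m$ for $T^{\Sigma(m)}$ and $\St^{\Sigma(m)}$. Define subcomplexes $X^\gen_\bullet(V)\se X^\ad_\bullet(V)$ of $\St(V)\otimes\z[V^{\bullet+1}]$ by
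\[
X^\ad_j(V)=\bigoplus_{m\in(V\setminus0)^{j+1}}\St^m_\ad\otimes m,\qquad
X^\gen_j(V)=\bigoplus_{m\text{ in general position}}\St^m_\gen\otimes m.
\]

We also need an affine version. For a vector space $U$, put
\[
\tilde U=F\oplus U,\qquad o=(1,0),\qquad \tilde u=(1,u)\quad(u\in U).
\]
Let $X_j^\aff(U)\se\St(U)\otimes\z[U^{j+1}]$ be spanned by the elements $[l]\otimes(u_0,\dots,u_j)$ for which all coordinates of all the $u_k$ in the basis $l$ are nonzero. Then no $\tilde u_k$ lies on a face of the simplex with vertices $(o,l)$. So we have a chain map
\begin{equation}\label{affmap}
X^\aff_\bullet(U)\arr X^\ad_\bullet(\tilde U),\qquad [l]\otimes u\mapsto[o,l]\otimes\tilde u.
\end{equation}

\begin{lem}\label{resol}
The complexes $X^\ad_\bullet(V)$ and $X^\gen_\bullet(V)$ are resolutions of $\St(V)$, and $X^\aff_\bullet(U)$ is a resolution of $\St(U)$.
\end{lem}
\begin{proof}
By Lemma~\ref{pres}, or by definition in the affine case, each chain is a finite combination of elements $[l]\otimes m$ of the complex. If $y$ lies outside finitely many suitable proper subspaces, then all the elements $[l]\otimes(y,m)$ belong to the complex too. So every cycle of the augmented complex bounds its cone with vertex $y$.
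\end{proof}

Let $\bar X^\ad_\bullet(V)$ be the quotient of $X^\ad_\bullet(V)$ by the summands for which $m$ does not span $V$. Let $\CA(V)\se\St(V)\otimes\St(V)$ be spanned by the elements $[l]\otimes[m]$ that come from admissible pairs of nondegenerate simplices.

\begin{prp}\label{aomoto}
The map $s\otimes m\mapsto s\otimes[m]$ induces an isomorphism
\[
\coker\big(\bar X^\ad_{n+1}(V)\arr\bar X^\ad_n(V)\big)\simeq\CA(V).
\]
Moreover $[L;M]\mapsto[l]\otimes[m]$ induces an isomorphism $A_n\simeq\CA(V)_{\GL(V)}$.
\end{prp}
\begin{proof}
Consider the double complex that is free, in bidegree $(p,q)$ with $p\geq-1$, on the pairs $(c,m)$. Here $c$ is a flag of $p+1$ members of $T(V)$, $m$ is a spanning tuple of $q+1$ nonzero vectors, and no member of $c$ lies in $\Sigma(m)$. We apply Lemma~\ref{pres} in both directions. For fixed $m$, the homology is $\St^m_\ad$ in degree $p=n-1$. For fixed $c$, it is $\St^c_\ad$ in degree $q=n$.

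So the total homology in degree $2n-1$ is, on the one hand, the cokernel in the statement. On the other hand, it is a subgroup of $\bigoplus_c\St^c_\ad$, summed over the complete flags. The identification sends $s\otimes m$ to $s\otimes[m]$. This map is therefore injective on the cokernel, and its image is $\CA(V)$.

Now let $\Lambda$ be the free abelian group on the admissible pairs of nondegenerate simplices. For fixed $M$, consider the combinations $\sum_k a_k(L^{(k)};M)$ in $\Lambda$ with $\sum_k a_k[l^{(k)}]=0$ in $\St(V)$. Let $R\se\Lambda$ be generated by these combinations and by the analogous ones with $L$ fixed. By Lemma~\ref{pres}, $\Lambda/R$ is the above cokernel.

Taking annihilators identifies $\St(V)$ with $\St(V^*)$. Up to a sign depending only on $n$, it takes $[l]$ to the apartment of the equations of $L_0,\dots,L_n$. Hence Lemma~\ref{pres}, applied to $V^*$, shows that dividing by $R$ is the same as imposing (1)--(3). Relation (4) passes to the coinvariants.
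\end{proof}

If $\dim U=n$, then \eqref{affmap} and Proposition~\ref{aomoto} give a homomorphism
\[
X_n^\aff(U)\arr A_n,\qquad s\otimes u\mapsto\lan s;u\ran.
\]
It is $\GL(U)$-invariant. It vanishes on boundaries and on affinely dependent tuples $u$.

\section{The homology of the stabilizers}

We use the following theorem of Suslin \cite[\S1]{Sus}, \cite[\S1]{NS}. If $F^\times$ acts on an $F$-vector space $N$ by scalars, then
\begin{equation}\label{suslin}
H_*(F^\times\ltimes N,\z)\simeq H_*(F^\times,\z).
\end{equation}
It plays the part of the hypothesis on triangular and diagonal matrices in \cite{MT}.

\begin{prp}\label{acyclic}
Let $m$ be a nonempty tuple of nonzero vectors that does not span $V$, and let $Q$ be its stabilizer in $\GL(V)$. Then
\[
H_*(Q,\St^m_\ad)=0\qquad\text{and}\qquad H_*(Q,\St^m_\gen)=0.
\]
\end{prp}
\begin{proof}
Let $E=\lan m\ran$, so that $Q$ is the pointwise stabilizer of $E$. Let $N=\Hom(V/E,E)\se Q$ be the subgroup acting trivially on $V/E$. Let $D\simeq F^\times\ltimes N$ be the subgroup acting on $V/E$ by scalars. Let $\tilde C$ be the augmented chain complex of $T^m$, in either case. The subgroup $D$ is normal in $Q$, so by Lemma~\ref{pres} it is enough to prove that $H_*(D,\tilde C)=0$.

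To a subspace $X$ attach the pair
\[
(X',X'')=\big(X\cap E,\ (X+E)/E\big).
\]
All members of $\Sigma(m)$ lie in $E$, so this pair determines whether $X$ belongs to $T^m$. Let $\CP$ be the poset of pairs that come from $T^m$.

For every flag there is a complement $U$ of $E$ such that each member $X$ of the flag equals $(X\cap E)\oplus(X\cap U)$. The group $N$ permutes the complements of $E$ transitively. It follows that the $N$-orbits of flags of $T^m$ are also its $D$-orbits, and that they correspond bijectively to the chains of $\CP$. It also follows that the stabilizer of a flag $c$ in $D$ is of the form $F^\times\ltimes N_c$, where $N_c$ is an $F$-subspace of $N$ and $F^\times$ maps isomorphically onto $D/N$. By Shapiro's lemma and \eqref{suslin},
\[
H_*(D,\tilde C)\simeq H_*(F^\times,\tilde C_N),
\]
and $\tilde C_N$ is the augmented chain complex of $\CP$. It remains to show that $\CP$ is contractible.

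Let $\CP^+\se\CP$ consist of the pairs with $X''\neq0$. In both cases it contains all pairs $(0,X'')$ with $X''\neq0$. So it is contracted by
\[
(X',X'')\geq(0,X'')\leq(0,V/E).
\]
In the case $\gen$ we have $\CP=\CP^+$, since no nonzero subspace of $E$ is transverse to $E$. In the case $\ad$, let $(Z,0)\in\CP$. Then $Z\neq E$, because $E\in\Sigma(m)$. Hence the poset of elements of $\CP^+$ above $(Z,0)$ is contracted by
\[
(X',X'')\geq(Z,X'')\leq(Z,V/E).
\]
By Quillen's Theorem~A, the inclusion $\CP^+\se\CP$ is a homotopy equivalence.
\end{proof}

\section{The groups $A_n(F)$ and $H_n(\GL_{n+1}(F),\St)$}

Let $G$ be a group and let $C_\bullet\arr S$ be a resolution by $G$-modules, not necessarily projective. By a \emph{cocycle} we mean a $G$-invariant homomorphism $C_n\arr B$ to an abelian group which vanishes on boundaries. It induces a homomorphism
\[
H_n(G,S)\simeq H_n(G,C_\bullet)\arr H_n((C_\bullet)_G)\arr B.
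\]
This construction is natural for maps of groups and of resolutions. It is also compatible with Shapiro's lemma and, for torsion free resolutions, with cross products.

The cocycles $X_n^\ad(F^{n+1})\arr A_n$ and $X_n^\aff(F^n)\arr A_n$ of Section~2 thus give homomorphisms
\[
\theta:H_n(\GL_{n+1}(F),\St(F^{n+1}))\arr A_n,\qquad
\rho:H_n(\GL_n(F),\St(F^n))\arr A_n.
\]

\begin{thm}\label{main1}
Let $F$ be an infinite field, $V=F^{n+1}$ and $G=\GL(V)$.
\par {\rm (i)} $H_j(G,\St(V))=0$ for $j<n$, and $\theta:H_n(G,\St(V))\arr A_n(F)$ is an isomorphism.
\par {\rm (ii)} The natural map $\coker\big(X^\gen_{n+1}(V)_G\arr X^\gen_n(V)_G\big)\arr A_n(F)$ is an isomorphism. Thus generic pairs generate $A_n(F)$, and every cocycle on $X_n^\gen(V)$ factors uniquely through $A_n(F)$.
\end{thm}
\begin{proof}
Let $X_\bullet$ be $X^\ad_\bullet(V)$ or $X^\gen_\bullet(V)$, and let $X'_\bullet$ be the subcomplex of non-spanning tuples. By Shapiro's lemma and Proposition~\ref{acyclic}, $H_*(G,X'_p)=0$ for all $p$. By Lemma~\ref{resol}, the spectral sequence of the pair $(X_\bullet,X'_\bullet)$ therefore takes the form
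\[
E^1_{p,q}=H_q(G,X_p/X'_p)\Longrightarrow H_{p+q}(G,\St(V)).
\]
Its columns $p<n$ are zero. Hence $H_j(G,\St(V))=0$ for $j<n$, and $H_n(G,\St(V))\simeq E^2_{n,0}$.

In the case $\ad$ we have $E^2_{n,0}=A_n$ by Proposition~\ref{aomoto}, and the edge map is $\theta$. In the case $\gen$, the group $E^2_{n,0}$ is the cokernel in (ii). The inclusion $X^\gen_\bullet(V)\se X^\ad_\bullet(V)$ covers the identity of $\St(V)$, so it identifies these two groups.
\end{proof}

\begin{rem}
The group $H_n(G,\St(V))$ is the homology in degree $2n$ of $BG$ relative to the homotopy orbits of the Tits building. For $n=1$ it is the second homology of $\GL_2(F)$ relative to the diagonal matrices, and the theorem identifies it with $A_1=F^\times$. This is the counterpart for $\GL_2$ of \cite[Theorem 8.3(i)]{MT}. Integral vanishing in the smaller range $j<n/2$ is proved in \cite{GKRW} for a wider class of rings.
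\end{rem}

\section{The product}

Taking $L_0$ as the hyperplane at infinity, we can write every generic pair as $\lan[l];u\ran$, where the vectors $o,l_1,\dots,l_n,\tilde u_0,\dots,\tilde u_n$ are in general position. We then call $(l;u)$ generic.

For tuples $u$ in $U$ and $u'$ in $U'$, let $u\times u'$ be the shuffle triangulation of their product in $U\oplus U'$. It defines a chain map
\begin{equation}\label{EZ}
X^\aff_\bullet(U)\otimes X^\aff_\bullet(U')\arr X^\aff_\bullet(U\oplus U')
\end{equation}
which covers the product of Steinberg modules. The product of \cite{BGSV} is given for generic $(l;u)$ and $(l';u')$ by
\begin{equation}\label{prism}
\lan[l];u\ran\cdot\lan[l'];u'\ran=\lan[l,l'];u\times u'\ran.
\end{equation}

The cross product, the block sum and the product of Steinberg modules make the direct sum $\bigoplus_{n,j}H_j(\GL_n(F),\St(F^n))$ a ring. Let $e$ be the generator of $H_0(\GL_1(F),\St(F))=\z$.

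\begin{prp}\label{product}
There is a unique homomorphism $A_a\otimes A_b\arr A_{a+b}$ satisfying \eqref{prism}. For $x\in H_a(\GL_a(F),\St(F^a))$ and $x'\in H_b(\GL_b(F),\St(F^b))$ we have
\[
\rho(x)=\theta(ex),\qquad\rho(xx')=\rho(x)\rho(x').
\]
\end{prp}
\begin{proof}
The formula $\rho(x)=\theta(ex)$ follows from \eqref{affmap}. For the rest we may assume that $a,b\geq1$.

Fix a generic $(l';u')$ in a space $U'$ of dimension $b$, and let $\dim V=a+1$. For a generator $[l]\otimes m$ of $X_a^\gen(V)$, let $p_i:V\arr V/\lan l_i\ran$ be the projection, and put
\[
\Phi([l]\otimes m)=\sum_{i=0}^a(-1)^i\big\lan[p_il_0,\dots,\widehat{p_il_i},\dots,p_il_a,l'];\ p_im\times u'\big\ran\in A_{a+b}.
\]
The terms are defined because all coordinates of the $m_k$ in the basis $l$ are nonzero. The expression depends linearly on $[l]$, through the components of \eqref{delta} with $\dim W=1$. So $\Phi$ is a $\GL(V)$-invariant homomorphism.

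If $m$ has $a+2$ entries, then
\[
\partial(p_im\times u')=p_i(\partial m)\times u'\pm p_im\times\partial u'.
\]
Each tuple of $p_im\times\partial u'$ lies in an affine hyperplane and contributes zero. Hence $\Phi$ is a cocycle, and it factors through $A_a$ by Theorem~\ref{main1}(ii).

Given a generic pair, scale its vertices $m_k$ so that their $l_0$-coordinates are $1$. For $i\neq0$ the tuple $p_im$ then lies in an affine hyperplane. Only the term $i=0$ of $\Phi$ survives, and it is the right side of \eqref{prism}. So this right side factors through $A_a$ in its first variable. It is symmetric in its two variables, since exchanging them multiplies both $[l,l']$ and $u\times u'$ by $(-1)^{ab}$. This proves existence, and uniqueness follows from Theorem~\ref{main1}(ii).

The elements $[l]\otimes u$ with $(o,l,\tilde u)$ in general position span a subcomplex of $X^\aff_\bullet(U)$. By the proof of Lemma~\ref{resol}, it is again a resolution. Hence the images of $x$ and $x'$ in the coinvariant complexes are represented by combinations of generic pairs. Now \eqref{EZ} and \eqref{prism} give $\rho(xx')=\rho(x)\rho(x')$.
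\end{proof}

\section{The coproduct}

Let $n=a+b$ with $a,b\geq1$. We write $[X\mid H_0,\dots;H'_0,\dots]$ for the class of the pair of simplices cut on $\PP(X)$ by the listed hyperplanes. For a generic pair, put
\begin{equation}\label{nu}
\begin{split}
\nu_{b,a}(L;M)=\sum_{I,J}\sgn(I,\bar I)\,\sgn(J,\bar J)\,&[M^{\bar J}\mid L_0,L_I;M_0,M_J]\\[-2mm]
&\otimes[L^I\mid L_0,L_{\bar I};M_0,M_{\bar J}],
\end{split}
\end{equation}
where $I$ and $J$ run over the subsets of $\{1,\dots,n\}$ with $b$ elements. This is the coproduct of \cite{BGSV}, \cite{Gon}, up to conventions for orientations and for the order of the two factors.

Let $\dim V=n+1$. Let $W\se V$ have dimension $a+1$, and put $U=V/W$, so that $\dim U=b$. The map $\delta$, Shapiro's lemma and the projection from the stabilizer of $W$ onto $\GL(U)\times\GL(W)$ give
\[
\Delta_{b,a+1}:H_n(\GL(V),\St(V))\arr H_n\big(\GL(U)\times\GL(W),\St(U)\otimes\St(W)\big).
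\]
The tensor product of our two cocycles is a cocycle on $X^\aff_\bullet(U)\otimes X^\ad_\bullet(W)$, supported in bidegree $(b,a)$. It defines a homomorphism $\rho\boxtimes\theta$ from the target of $\Delta_{b,a+1}$ to $A_b\otimes A_a$. We compute the composite using a smaller resolution.

Let $\CO_\bullet(W)$ be the image of $X^\ad_\bullet(W)$ in $\St(W)\otimes\Omega_\bullet(W)$. Let $\CO^\aff_\bullet(U)$ be the image of $X^\aff_\bullet(U)$ in $\St(U)\otimes\Omega_\bullet(\tilde U)$ under $s\otimes u\mapsto s\otimes[\tilde u]$. Forming cones as in Lemma~\ref{resol} shows that these are resolutions of $\St(W)$ and $\St(U)$. They are torsion free, and they have lengths $a$ and $b$. By Proposition~\ref{aomoto}, our cocycles factor through their top terms. We splice them:
\[
\CS_j(W)=\begin{cases}
\CO_j^\aff(U)\otimes\St(W)&\text{if }0\leq j<b,\\
\CO_b^\aff(U)\otimes\CO_{j-b}(W)&\text{if }j\geq b.
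\end{cases}
\]
The differential on $\CS_j(W)$ is $\partial\otimes1$ for $j<b$ and $(-1)^b\,1\otimes\partial$ for $j>b$. For $j=b$ it is $\partial\otimes\epsilon$, where $\epsilon$ is the augmentation. Then $\CS_\bullet(W)$ is a resolution of $\St(U)\otimes\St(W)$ of length $n$.

There is a map of resolutions $\CO^\aff_\bullet(U)\otimes\CO_\bullet(W)\arr\CS_\bullet(W)$. It is the identity in the bidegrees $(b,q)$, it is $1\otimes\epsilon$ in the bidegrees $(p,0)$ with $p<b$, and it is zero elsewhere. Hence the cocycle
\begin{equation}\label{top}
\CS_n(W)=\CO_b^\aff(U)\otimes\CO_a(W)\arr A_b\otimes A_a
\end{equation}
also induces $\rho\boxtimes\theta$.

Let $m=(m_0,\dots,m_j)$ be in general position, and suppose that $W\in T^m_\gen$. Write $\tilde m_k=(1,m_k+W)\in\tilde U$. For $|J|=b$, the subspace $\lan m_J\ran$ is a complement of $W$. Let $\pi_J:V\arr W$ be the projection along it. Define
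\[
\kappa_W(m)=\begin{cases}
[\tilde m_0,\dots,\tilde m_j]&\text{if }j<b,\\[1mm]
\displaystyle\sum_{J\se\{1,\dots,j\},\ |J|=b}\sgn(J,\bar J)\,[\tilde m_0,\tilde m_J]\otimes[\pi_Jm_0,\pi_Jm_{\bar J}]&\text{if }j\geq b.
\end{cases}
\]
Let $\delta_W$ be the component of $\delta$ at $W$.

\begin{lem}\label{kappa}
After reordering the tensor factors, $s\otimes m\mapsto\sum_W\delta_W(s)\otimes\kappa_W(m)$ is a $\GL(V)$-equivariant chain map
\[
\kappa:X^\gen_\bullet(V)\arr\bigoplus_{\dim W=a+1}\CS_\bullet(W)
\]
which covers the corresponding components of $\delta$.
\end{lem}
\begin{proof}
For a generator $[l]\otimes m$, the vectors of $l$ and $m$ together are in general position. So for $W=\lan l_{\bar I}\ran$, all coordinates of $m_k+W$ in the basis $l_I$ are nonzero. The same holds for the coordinates of $\pi_Jm_k$, with $k\notin J$, in the basis $l_{\bar I}$. Therefore $\kappa$ takes values in the stated complex. Equivariance is clear.

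Compatibility with the differential on $X^\gen_j(V)$ is clear for $j\leq b$. For larger $j$ we rewrite $\kappa_W$. For $y\in U$ and $j\geq b$, put
\[
\kappa^y(m)=(-1)^b\sum_{J\se\{0,\dots,j\},\ |J|=b}\sgn(J,\bar J)\,[\tilde y,\tilde m_J]\otimes[\pi_Jm_{\bar J}]\ \in\ \Omega_b(\tilde U)\otimes\Omega_{j-b}(W).
\]
For $y=m_0+W$, the terms with $0\in J$ vanish, and $\kappa^y(m)=\kappa_W(m)$.

We claim that $\kappa^y(m)$ does not depend on $y$. For $j>n$ it is zero. Let $j\leq n$, so that the $m_k$ are independent. Expand $\kappa^y(m)-\kappa^{y'}(m)$ by means of the relations $\partial[\tilde y',\tilde y,\tilde m_J]=0$. For a set $K$ of $b-1$ indices, the coefficient of $[\tilde y',\tilde y,\tilde m_K]$ is
\begin{equation}\label{coef}
\pm\sum_{r=0}^q(-1)^r\big[\pi_{K\cup\{i_r\}}\,m_{\bar K\setminus\{i_r\}}\big],\qquad\text{where }\bar K=\{i_0<\dots<i_q\}.
\end{equation}
The space $W$ embeds in $V/\lan m_K\ran$ as the kernel of a linear form $f$, and $f(m_{i_r})\neq0$ for all $r$. Put $p_r=m_{i_r}/f(m_{i_r})$ in this quotient. Then $\pi_{K\cup\{i_r\}}m_{i_t}$ is a nonzero multiple of $p_t-p_r$. So \eqref{coef} vanishes by Lemma~\ref{diff}, and the claim follows.

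We may thus replace $\kappa_W$ by $\kappa^0$ in all degrees $j\geq b$. Suppose that $i$ is in position $r$ of $\bar J$, counting from $0$. Then
\[
(-1)^i\,\sgn(J,\bar J\setminus\{i\})=(-1)^{b+r}\,\sgn(J,\bar J).
\]
Hence $\kappa^0\partial=(-1)^b(1\otimes\partial)\kappa^0$ in the degrees $j>b$, term by term.
\end{proof}

\begin{prp}\label{coproduct}
There is a unique homomorphism $\nu_{b,a}:A_n\arr A_b\otimes A_a$ which is given by \eqref{nu} on generic pairs. Moreover
\[
(\rho\boxtimes\theta)\circ\Delta_{b,a+1}=(-1)^b\,\nu_{b,a}\circ\theta.
\]
\end{prp}
\begin{proof}
The composite of $\kappa$ with \eqref{top} is a cocycle on $X_n^\gen(V)$. By Theorem~\ref{main1}(ii), it factors through a homomorphism $\varphi:A_n\arr A_b\otimes A_a$. By naturality, $\varphi\circ\theta=(\rho\boxtimes\theta)\circ\Delta_{b,a+1}$. We must show that $\varphi[L;M]=(-1)^b\nu_{b,a}(L;M)$ for every generic pair.

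Let $x_0,\dots,x_n$ be the coordinates in the basis $l$, so that $L_i=\ker x_i$. Scale the vertices of $M$ so that $x_0(m_k)=1$ for all $k$. Consider the term of \eqref{delta} indexed by a subset $I\se\{0,\dots,n\}$ with $b$ elements. If $0\in I$, then $x_0$ descends to $U$, and all the points $m_k+W$ lie in the affine hyperplane $x_0=1$. Hence $\kappa_W(m)=0$. Taking complements in $\{1,\dots,n\}$ from now on, we obtain
\[
\varphi[L;M]=(-1)^b\sum_{I,J}\sgn(I,\bar I)\sgn(J,\bar J)\,
\big([o,l_I]\otimes[\tilde m_0,\tilde m_J]\big)\otimes\big([l_0,l_{\bar I}]\otimes[\pi_Jm_0,\pi_Jm_{\bar J}]\big),
\]
where $W=L^I$ in the term indexed by $I,J$.

The map $v\mapsto(x_0(v),v+W)$ restricts to an isomorphism from $M^{\bar J}=\lan m_0,m_J\ran$ onto $\tilde U$. It identifies the first factor of \eqref{nu} with the first factor above. In the second factor, the hyperplane opposite to $l_k$ is $L_k\cap W$, and the one opposite to $\pi_Jm_k$ is $M_k\cap W$. So the second factors agree as well.
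\end{proof}

We define $\nu_{0,n}(z)=1\otimes z$ and $\nu_{n,0}(z)=z\otimes1$, and we put $\nu=\sum\nu_{b,a}$.

\section{The Hopf algebra $A_\bullet(F)_\q$ and algebraic $K$-theory}

From now on all groups are tensored with $\q$. Let $\mathbf R=\bigoplus_nC_*(\GL_n(F),\q)$ be the $E_\infty$-algebra given by block sum, graded by the rank $n$. Its $E_\infty$-homology $H^{E_\infty}_{n,d}$ is the Harrison homology of a commutative model of $\mathbf R$, and so it carries a cobracket. By \cite[Theorems A and B]{GKRW},
\begin{equation}\label{vanish}
H^{E_\infty}_{1,0}=\q,\qquad H^{E_\infty}_{n,d}=0\ \text{ for all other $(n,d)$ with }d\leq2n-2.
\end{equation}
The Goncharov Lie coalgebra of \cite{KRS1} is $\CG(F)=\bigoplus_{n\geq1}H^{E_\infty}_{n,2n-1}$, equipped with the component of this cobracket that takes values in $\CG(F)\otimes\CG(F)$.

Put $\CH_{n,j}=H_j(\GL_n(F),\St(F^n)_\q)$. We give $\CH=\bigoplus\CH_{n,j}$ the product of Section~5, and the coproduct $\Delta$ obtained from $\delta$ as in Section~6, followed by the K\"unneth isomorphism. Interchanging elements of bidegrees $(n,j)$ and $(n',j')$ introduces the sign $(-1)^{nn'+jj'}$.

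The next statement is known; see \cite[\S6]{GKRW} and \cite[\S1.3]{KRS1}. Hopf algebras of this kind were introduced in \cite{AMP} and \cite{BCGP}. We recall the argument in order to identify the operations.

\begin{prp}\label{hopf}
$\CH$ is a commutative bigraded Hopf algebra. Its indecomposables in bidegree $(n,j)$ are $H^{E_\infty}_{n,n+j-1}$, and $\Delta$ induces the cobracket of $E_\infty$-homology on them.
\end{prp}
\begin{proof}
Consider functors on the groupoid of vector spaces, with the convolution product defined by direct sum. The constant functor $\q$ is a commutative algebra. Passing to homotopy orbits is symmetric monoidal and takes this algebra to $\mathbf R$. The value of its bar construction on $V$ is spanned in degree $p$ by the decompositions $V=V_1\oplus\dots\oplus V_p$ with all $V_i\neq0$. The product is the shuffle product and the coproduct is deconcatenation.

Send a decomposition to the flag of the subspaces $V_i\oplus\dots\oplus V_p$. This is a map to the shifted augmented chain complex of $T(V)$. It is an isomorphism on $\GL(V)$-equivariant homology, because parabolic subgroups have the same homology as their Levi factors \cite[\S1]{NS}. It takes shuffles to shuffles, and deconcatenation to the cutting of flags. Identify $[v_1,\dots,v_n]$ with the image of the shuffle product of the lines $\lan v_1\ran,\dots,\lan v_n\ran$. The two operations then become concatenation and \eqref{delta}.

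Thus $\CH$ is the homology of the bar construction of $\mathbf R$, with $\CH_{n,j}$ in degree $n+j$. (Our sign rule becomes the rule for the total degree when both operations are twisted by $(-1)^{nj'}$.) In characteristic zero, the bar construction of a commutative differential graded algebra is the free commutative algebra on its indecomposables. These form the suspended Harrison complex with its cobracket. The proposition follows by taking homology.
\end{proof}

\begin{thm}\label{main2}
Let $F$ be an infinite field. The product \eqref{prism} and the coproduct \eqref{nu} make $A_\bullet(F)_\q$ a connected commutative graded Hopf algebra. Its Lie coalgebra of indecomposables is naturally isomorphic to $\CG(F)$.
\end{thm}
\begin{proof}
The algebra $\CH$ is free graded-commutative on its indecomposables. By \eqref{vanish}, these consist of the odd element $e\in\CH_{1,0}$ and of classes of bidegree $(n,j)$ with $j\geq n$. Since $e$ is primitive, $\CH/e\CH$ is a Hopf algebra, and it vanishes for $j<n$. Therefore
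\[
\CD=\bigoplus_n\CD_n,\qquad\CD_n=\CH_{n,n}/e\CH_{n-1,n},
\]
is a commutative Hopf subalgebra of $\CH/e\CH$, and its indecomposables form the Lie coalgebra $\CG(F)$. Here the twist $(-1)^{nn'}$ between the two sign rules is removed by rescaling $\CD_n$ by $(-1)^{n(n-1)/2}$.

By freeness, multiplication by $e$ is an isomorphism $\CD_n\arr\CH_{n+1,n}$. So Theorem~\ref{main1} and Proposition~\ref{product} show that $\rho$ induces an isomorphism of algebras $\CD\arr A_\bullet(F)_\q$.

It remains to compare the coproducts. Let $x\in\CH_{n,n}$ and $n=a+b$ with $a,b\geq1$. Let $\sum x'\otimes x''$ be the component of $\Delta x$ in $\CH_{b,b}\otimes\CH_{a,a}$. We have $\Delta(ex)=(e\otimes1+1\otimes e)\Delta x$. Hence the component of $\Delta(ex)$ in $\CH_{b,b}\otimes\CH_{a+1,a}$ is
\[
(-1)^b\sum x'\otimes ex''\pmod{e\CH\otimes\CH}.
\]
The map $\rho$ vanishes on $e\CH_{b-1,b}$. So Proposition~\ref{coproduct} gives
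\[
\nu_{b,a}(\rho(x))=\nu_{b,a}(\theta(ex))=\sum\rho(x')\otimes\theta(ex'')=\sum\rho(x')\otimes\rho(x'').
\]
Thus $\rho$ takes the coproduct of $\CD$ to $\nu$.
\end{proof}

Let $H^i(A_\bullet(F)_\q)_n$ be the cohomology of the reduced cobar complex
\[
A_n(F)_\q\arr\bigoplus_{0<b<n}A_b(F)_\q\otimes A_{n-b}(F)_\q\arr\cdots\arr A_1(F)_\q^{\otimes n},
\]
placed in degrees $1,\dots,n$. The cohomology of a connected commutative graded Hopf algebra over $\q$ is the Chevalley--Eilenberg cohomology of its indecomposables. So for every infinite field, Theorem~\ref{main2} gives
\begin{equation}\label{CE}
H^i(A_\bullet(F)_\q)_n\simeq H^i(\CG(F))_n.
\end{equation}

\begin{cor}\label{number}
Let $F$ be a number field. Then $A_\bullet(F)_\q$ is isomorphic to the fundamental Hopf algebra of the category of mixed Tate motives over $F$, and for all $1\leq i\leq n$,
\[
H^i(A_\bullet(F)_\q)_n\simeq K^{(n)}_{2n-i}(F)_\q=\begin{cases}K_{2n-1}(F)_\q&\text{if }i=1,\\0&\text{if }i>1.\end{cases}
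\]
\end{cor}
\begin{proof}
The main theorem of \cite{KRS2} (see also \cite[\S1.1.2]{KRS1}) states that $\CG(F)$ is isomorphic, as a graded Lie coalgebra, to the fundamental Lie coalgebra of the category of mixed Tate motives over $F$ with rational coefficients. A connected commutative graded Hopf algebra over $\q$ is determined by its Lie coalgebra. So the first claim follows from Theorem~\ref{main2}.

The cobar complex now computes the groups $\mathrm{Ext}^i(\q(0),\q(n))$ in this category. They equal $K_{2n-1}(F)_\q$ for $i=1$ and vanish for $i>1$. By Borel's computation, they agree with $K^{(n)}_{2n-i}(F)_\q$ \cite[\S1]{DG}.
\end{proof}

\begin{cor}
Let $F$ be an infinite field. The quotient of $A_3(F)_\q$ by products is isomorphic to Goncharov's group $B_3(F)_\q$. Moreover $H^2(A_\bullet(F)_\q)_3\simeq K_4^{(3)}(F)_\q$, and there is an exact sequence
\[
K_4^{(2)}(F)_\q\otimes F^\times\arr K_5^{(3)}(F)_\q\arr H^1(A_\bullet(F)_\q)_3\arr0.
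\]
\end{cor}
\begin{proof}
The same statements for $\CG(F)$ are Theorems C.c and B of \cite{KRS1}. Apply Theorem~\ref{main2} and \eqref{CE}.
\end{proof}

\begin{rem}
By \eqref{CE}, statement (II) for an infinite field $F$ is equivalent to Conjecture~A.b of \cite{KRS1} for $F$, which we do not prove in general. Note also that the product and the coproduct are defined over $\z$, but that we have verified the Hopf algebra axioms only over $\q$.
\end{rem}

\end{document}
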